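\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cert}{\mathrm{cert}}
\newcommand{\imm}{\mathrm{imm}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\cB}{\mathcal{B}}

\title{Superlinear Formula Bounds for Approximate Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A formula that tells $n$-bit strings with at most $n/3$ ones from those with at least $2n/3$ ones must read $\Omega(n)$ of the bits. A 1956 argument of Moore and Shannon shows that a \emph{monotone} formula for this ``approximate majority'' problem needs size $\Omega(n^2)$. For formulas with negations and unrestricted depth, to our knowledge even linear size had not been ruled out. We prove that De Morgan formulas need size $n\cdot 2^{\Omega(\sqrt{\log n})}$, that formulas over the full binary basis need size $n\cdot 2^{\Omega((\log n)^{1/3})}$, and that no finite basis admits linear size. The first bound comes from a structural theorem: every De Morgan formula of size $L$ can be made constant by fixing $L/2^{\Omega(\sqrt{\log L})}$ variables. We then show that this theorem is nearly optimal, by constructing formulas of size $t\cdot 2^{O(\sqrt{\log t\log\log t})}$ that cannot be made constant by fixing fewer than $t$ variables. The least size of such a formula is thus $t\cdot 2^{(\log t)^{1/2+o(1)}}$, and the same holds for formulas of algebraic immunity $t$.
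\end{abstract}

\section{Introduction}\label{sec:intro}

Consider counting the ones in an $n$-bit string, but only crudely: for a fixed $\eps\in(0,1/2)$ we must output $0$ if there are at most $\eps n$ ones and $1$ if there are at least $(1-\eps)n$. Any Boolean function that does so is called an \emph{$\eps$-approximate majority} (or promise majority). With randomness the task is trivial, since a random input bit is the right answer with probability at least $1-\eps$. Without randomness, Valiant's amplification method gives a monotone formula of size $O(n^2)$ \cite{Valiant84,Boppana85}, and the length--width inequality of Moore and Shannon \cite{MooreS56} shows that no monotone formula does better. Superlinear lower bounds are also known for circuits of constant depth \cite{ChaudhuriR96,KoppartyS18,Cook20}. For formulas with negations and no restriction on depth, we are aware of nothing beyond the trivial $\Omega(n)$.

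Our main result is that linear size is impossible, whichever finite set of gates is allowed. The proof goes through two standard measures. Let $\cert(f)$ be the least number of variables one can fix so as to make $f$ constant. Let $\imm(f)$, the \emph{algebraic immunity}, be the least degree of a nonzero multilinear polynomial $p$ over $\mathbb F_2$ such that $f$ is constant on $\{x:p(x)=1\}$. Taking $p$ to be a product of literals shows $\imm(f)\le\cert(f)$. Every $\eps$-approximate majority has $\imm(f)>\eps n$ (see Lemma~\ref{lem:tolerant}).

\begin{theorem}\label{thm:main}
There are constants $c>0$ and $c_d>0$ for $d\ge2$ such that, for every fixed $\eps\in(0,1/2)$, a formula computing an $\eps$-approximate majority of $n$ bits has size
\begin{enumerate}
\item[(a)] $\Omega\bigl(n\cdot 2^{c\sqrt{\log n}}\bigr)$ if it is a De Morgan formula;
\item[(b)] $\Omega\bigl(n\cdot 2^{c(\log n)^{1/3}}\bigr)$ if it may use all gates with two inputs;
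\item[(c)] $\Omega\bigl(n(\log n)^{c_d}\bigr)$ if it may use all gates with at most $d$ inputs, for fixed $d$.
\end{enumerate}
The same bounds hold, with $t$ in place of $n$, for every function $f$ with $\imm(f)\ge t$. For (a) it is enough that $\cert(f)\ge t$.
\end{theorem}

A monotone formula of size $L$ always has $\cert(f)\le\sqrt L$, and parity, which has the largest possible value of $\cert$, needs De Morgan formulas of quadratic size \cite{Khrapchenko71}. One might therefore expect that $\cert(f)\ge t$ forces size about $t^2$, and that the factor $2^{c\sqrt{\log t}}$ is an artifact of our proof. Our second theorem shows that this factor is essentially the truth.

\begin{theorem}\label{thm:upper}
For every integer $t\ge4$ there is a De Morgan formula of size
\[
t\cdot 2^{O(\sqrt{\log t\,\log\log t})}
\]
computing a function $f$ with $\cert(f)\ge\imm(f)\ge t$.
\end{theorem}

Together the two theorems determine the De Morgan formula size needed for $\cert(f)\ge t$, and for $\imm(f)\ge t$, up to a factor $O(\sqrt{\log\log t})$ in the exponent of the overhead. They do not determine the formula size of approximate majority itself, which we leave between $n^{1+o(1)}$ and $O(n^2)$. Theorem~\ref{thm:upper} shows that a bound of $n^{1+\Omega(1)}$ cannot follow from the size of either measure alone.

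One reason to care about such a crude form of counting is that it is the form used in derandomization \cite{AjtaiB84,Viola09}. To remove the randomness from a bounded-error probabilistic formula on $n$ inputs, one takes an approximate majority of $O(n)$ samples of it, which multiplies the size by $O(n^2)$. Approximate majority itself has probabilistic formulas of size one. Theorem~\ref{thm:main} thus shows that, for promise problems, no method of derandomization can bring this factor down to $O(n)$. Algebraic immunity is also of interest for its own sake, as a measure of resistance to algebraic attacks on stream ciphers \cite{CourtoisM03}.

\subsection{Comparison with previous bounds}\label{sec:previous}

The closest earlier works are those of Chaudhuri and Radhakrishnan \cite{ChaudhuriR96} and of Kopparty and Srinivasan \cite{KoppartyS18}. The former showed that an $\mathsf{AC}^0$ circuit of near-linear size can be made constant by fixing $o(n)$ variables, and deduced that approximate majority has no $\mathsf{AC}^0$ circuits of size $n^{1+o(1)}$. The latter extended this to circuits with parity gates, replacing restrictions by polynomials $p$ as above, which they call certifying polynomials. We take from these papers the route to approximate majority through $\cert$ and $\imm$. Their bounds concern constant depth, whereas the formulas here may have any depth.

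For \emph{exact} majority much more is known. Khrapchenko \cite{Khrapchenko71} proved $\Omega(n^2)$ for De Morgan formulas. A line of work starting with Hodes and Specker \cite{HodesS68,Pudlak84} treats richer bases, and it leads to the bound $\Omega(n\log n)$ of Fischer, Meyer and Paterson \cite{FischerMP82} for the full binary basis and of Cherukhin \cite{Cherukhin00} for every finite basis. These arguments rely on the sharp threshold. Khrapchenko's needs many pairs of adjacent inputs with different outputs, while the promise specifies no such pair. The others fix all but a small fraction of the variables and use the fact that majority can remain a nontrivial function of the rest, while an approximate majority may well have become constant. We note that Theorem~\ref{thm:main}(b) exceeds the bound of \cite{FischerMP82} by more than any power of $\log n$, although it concerns an easier problem.

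\subsection{Overview of approach}\label{sec:overview}

We begin with the monotone argument. A formula of AND and OR gates is forced to $0$ by a set of leaves obtained by keeping both inputs of each OR and one input of each AND, and dually it is forced to $1$. Among all these sets there is one of size at most $\sqrt L$. With negations this set may contain both $x_i$ and $\neg x_i$, and is then useless.

Our upper bound exploits such conflicts through the pigeonhole principle. Take $m$ disjoint ANDs $T_1,\ldots,T_m$ of $m$ variables each, and $m/2$ registers that each hold a number in $\{1,\ldots,m\}$. Let $G$ say that every $T_i$ is either true or has its index in some register. This takes size $O(m^2\log m)$. To force $G=1$ one must satisfy half of the $T_i$, which takes $m^2/2$ variables. To force $G=0$ still takes $\Omega(m)$ variables, since a few false $T_i$ can be excused by the free registers. An OR of $m$ copies of $G$ then has $\cert=\Omega(m^2)$ and size only $O(m^3\log m)$. To approach linear size we let registers excuse whole groups of the $T_i$, connect them sparsely, and protect their bits by the construction itself, applied recursively.

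For the lower bound we avoid conflicts by only using forcing sets that are read off an actual input. We then have no say in which set we get, so we need \emph{all} the sets forcing $0$ (or all those forcing $1$) to be small. We show that this can be arranged by deleting at most half of the formula. Suppose we already know how to make smaller formulas constant, with a value we do not control, at a price of $\rho$ variables per leaf. We pay this price for the half to be deleted, and the other half then costs almost nothing. The price thus drops by a constant factor whenever the size grows by a factor $\mathrm{poly}(1/\rho)$, which gives $\rho=2^{-\Omega(\sqrt{\log L})}$. When XOR gates are present, either the formula has low degree or there is a range of scales in which its XOR gates can be removed at moderate cost.

\subsection{Notation}\label{sec:notation}

Logarithms are base $2$, and $c,C$ are positive constants whose values may differ between occurrences. A formula is a tree of gates with literals at its leaves, and its size $|F|$ is the number of leaves. The constants $0$ and $1$ are formulas of size $0$. We identify a node with the subformula rooted at it. De Morgan formulas have two-input AND and OR gates. Adding XOR gives the full binary basis, since negations can be moved to the leaves. In each class we consider, negating a formula or substituting a constant for a subformula does not increase the size.

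We say that $f$ can be \emph{forced to $z$ from outside} a set $S$ of variables if some assignment to the variables not in $S$ makes $f$ identically $z$. We call $f$ \emph{$t$-tolerant} if it can be forced to either value from outside every set of fewer than $t$ variables.

\section{Upper bound for certificate size and immunity}\label{sec:upper}

We prove Theorem~\ref{thm:upper} by constructing tolerant functions. This suffices by the following standard argument.

\begin{lemma}\label{lem:tolerant}
If $f$ is $t$-tolerant then $\imm(f)\ge t$. In particular, every $\eps$-approximate majority has $\imm(f)>\eps n$.
\end{lemma}
\begin{proof}
Let $p$ be a nonzero multilinear polynomial of degree less than $t$, and let $S$ be the set of variables of a monomial of top degree. This monomial survives every assignment to the variables outside $S$, so every such assignment extends to a point where $p=1$. Applying this to the two forcing assignments shows that $f$ takes both values on $\{p=1\}$. An $\eps$-approximate majority is $(\lfloor\eps n\rfloor+1)$-tolerant, as one sees by setting all variables outside $S$ to $0$, or all to $1$.
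\end{proof}

Let $\Lambda(t)$ be the least size of a De Morgan formula computing a $t$-tolerant function. An OR of $t$ disjoint ANDs of $t$ variables shows $\Lambda(t)\le t^2$. Write
\[
E(h)=\max_{0\le j\le h}\Lambda(2^j)/2^j .
\]
Section~\ref{sec:gadget} builds a formula with unequal tolerance for the two values, and Section~\ref{sec:recursion} balances it and solves the resulting recurrence.

\subsection{Construction description and analysis}\label{sec:gadget}

We need a weak form of the concentrators of Pinsker \cite{Pinsker73}.

\begin{lemma}\label{lem:concentrator}
For integers $k\ge1$ and $m\ge2k$ there is a bipartite graph between $m$ nodes and $2k$ registers in which each node has at most $D=\lceil2\log m\rceil+2$ neighbors, and every set of at most $k$ nodes can be matched to distinct adjacent registers.
\end{lemma}
\begin{proof}
Let each node choose $D$ registers independently and uniformly. If the conclusion fails then, by Hall's theorem, for some $1\le i\le k$ there are $i$ nodes whose choices all lie in a set of $i$ registers. The probability of this is at most $\sum_{i\ge1}m^i(2k)^i2^{-Di}\le\sum_{i\ge1}4^{-i}<1$.
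\end{proof}

Fix integers $h,M\ge1$ and let $m=(h+1)2^{h+3}$. Take a forest of $8(h+1)$ complete binary trees of height $h$. Its leaves form level $0$, and level $j$ has $m/2^j$ nodes. Give the nodes of each level distinct names of $\lambda=\lceil\log m\rceil$ bits.

For $0\le j\le h$ let $k_j=2^{h-j+1}$, and connect the nodes of level $j$ to $2k_j$ registers as in Lemma~\ref{lem:concentrator}. A register of level $j$ consists of $\lambda$ copies of a smallest $2^j$-tolerant formula, each on its own variables. It \emph{displays} a node $v$ of level $j$ if its $\lambda$ outputs spell the name of $v$. This condition is an AND of $\lambda$ formulas or their negations, and has size $\lambda\Lambda(2^j)$. Let $\sigma_v$ be the formula saying that some register adjacent to $v$ displays $v$. For each leaf $v$ let $T_v$ be an AND of $M$ new variables. Define
\[
F_v=\begin{cases}
\sigma_v\vee T_v&\text{if $v$ is a leaf,}\\
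\sigma_v\vee(F_{v'}\wedge F_{v''})&\text{if $v$ has children $v',v''$,}
\end{cases}
\]
and let $G$ be the AND of $F_v$ over the roots $v$ of the forest.

\begin{theorem}\label{thm:gadget}
The formula $G$ has size at most $C2^h\bigl(hM+h^4E(h)\bigr)$. It can be forced to $0$ from outside any set of fewer than $M2^h$ variables, and to $1$ from outside any set of fewer than $2^h$ variables.
\end{theorem}
\begin{proof}
The $T_v$ have total size $mM$. Since $\lambda$ and all degrees are $O(h)$, the $\sigma_v$ of level $j$ have total size $(m/2^j)\cdot O(h^2)\cdot\Lambda(2^j)=O(mh^2E(h))$. Summing over the $h+1$ levels gives the size bound.

Suppose $|S|<M2^h$, and set every variable outside $S$ to $0$. Fewer than $2^h<m/2$ of the $T_v$ have all their variables in $S$, so more than $m/2$ of them are now $0$. Whatever the values on $S$, each register displays at most one node. The number of leaves lying at or below a displayed node is therefore at most
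\[
\sum_{j=0}^h2k_j\cdot2^j=(h+1)2^{h+2}=m/2 .
\]
Hence there is a leaf $v$ with $T_v=0$ such that $\sigma_w=0$ for all $w$ on the path from $v$ to its root. Then $F_w=0$ along this path, and $G=0$.

Now suppose $|S|<2^h$. Call a register of level $j$ \emph{jammed} if at least $2^j$ of its variables are in $S$. Registers have disjoint variables, so fewer than $2^{h-j}$ registers of level $j$ are jammed. In particular none is jammed at level $h$. By tolerance, a register that is not jammed can be forced from outside $S$ to display any node of its level.

Set all variables of the $T_v$ outside $S$ to $1$, and let $N_0$ be the set of leaves $v$ such that $T_v$ has a variable in $S$. We go up the levels, maintaining a set $N_j$ of at most $k_j$ nodes of level $j$ such that $F_v$ is already forced to $1$ for all other nodes $v$ of that level. This holds for $j=0$. Given $N_j$, match it to distinct adjacent registers, and force each matched register that is not jammed to display its partner. Now $F_v$ is forced to $1$ at level $j$ unless $v$ was matched to a jammed register. If $j<h$, let $N_{j+1}$ be the set of parents of these exceptional nodes; then $|N_{j+1}|<2^{h-j}=k_{j+1}$, as required. If $j=h$ there are no exceptional nodes, so $G$ is forced to $1$.
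\end{proof}

\subsection{Recursion analysis}\label{sec:recursion}

Let $M=2^\mu$ and take the OR of $M$ copies of $G$ on disjoint variables. A set of fewer than $M2^h$ variables meets some copy in fewer than $2^h$ variables, and every copy in fewer than $M2^h$. By Theorem~\ref{thm:gadget} the OR is thus $2^{h+\mu}$-tolerant, and so
\begin{equation}\label{eqn:recurrence}
\Lambda(2^{h+\mu})/2^{h+\mu}\le C\bigl(h2^\mu+h^4E(h)\bigr)\qquad\text{for all }h\ge1 .
\end{equation}
Given $t\ge4$, put $r=\lceil\log t\rceil$, $\mu=\lceil\sqrt{r\log r}\rceil$ and $Q=Cr^4$, with $C\ge1$. The bound $\Lambda(2^j)\le4^j$ gives $E(i)\le2^\mu$ for $i\le\mu$. With \eqref{eqn:recurrence} it follows that $E(i)\le Q(2^\mu+E(i-\mu))$ for $\mu<i\le r$. Therefore
\[
E(r)\le2^\mu(2Q)^{r/\mu}=2^{O(\sqrt{r\log r})} .
\]
Since $\Lambda(t)\le\Lambda(2^r)\le2tE(r)$, Lemma~\ref{lem:tolerant} yields Theorem~\ref{thm:upper}.

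\begin{remark}
The proof of Lemma~\ref{lem:tolerant} works over any field, with $\{p\ne0\}$ in place of $\{p=1\}$. The formula of Theorem~\ref{thm:upper} thus has immunity at least $t$ over all fields at once.
\end{remark}

\section{Size lower bound}\label{sec:lower}

We now prove that every formula can be made constant at sublinear cost.

\begin{theorem}\label{thm:structure}
Let $f$ be computed by a formula of size $L\ge2$.
\begin{enumerate}
\item[(a)] For De Morgan formulas, $\cert(f)=O\bigl(L/2^{c\sqrt{\log L}}\bigr)$.
\item[(b)] For the full binary basis, $\imm(f)=O\bigl(L/2^{c(\log L)^{1/3}}\bigr)$.
\item[(c)] For arbitrary gates with at most $d$ inputs, where $d$ is fixed, $\imm(f)=O\bigl(L/(\log L)^{c_d}\bigr)$.
\end{enumerate}
\end{theorem}

This implies Theorem~\ref{thm:main}. Indeed, if the relevant measure is at least $t$ then $L\ge t$, so we may replace $L$ by $t$ in the denominators and rearrange. For approximate majority, Lemma~\ref{lem:tolerant} allows $t=\eps n$. We prove (a) and (b) in this section and (c) in the appendix.

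\paragraph{The induction.}
Fix one of the three classes of formulas, and let $d$ be its fan-in. Let $V\subseteq\{0,1\}^n$ be nonempty. A \emph{refinement of $V$ of cost $q$} is a nonempty set of the form $V\cap\{p=1\}$, where $p$ is a polynomial over $\mathbb F_2$ of degree at most $q$. In the De Morgan case we require $p$ to be a product of at most $q$ literals. Multiplying polynomials shows that costs add under successive refinements. To \emph{settle} a formula on $V$ is to pass to a refinement on which it is constant. We study the statement
\begin{center}
$\PP(\rho,s)$: every formula $F$ in the class can be settled on every nonempty $V$ at cost $\rho|F|+s$,
\end{center}
where $0<\rho\le1$ and $s\ge1$. Taking $V=\{0,1\}^n$, it implies $\imm(F)\le\rho|F|+s$, and in the De Morgan case $\cert(F)\le\rho|F|+s$. The statement $\PP(1,1)$ holds, since we can fix the variables of $F$ to their values at some $x\in V$.

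The source of all our savings is the next lemma. Its two weights adapt the length and width of \cite{MooreS56}.

\begin{lemma}\label{lem:andor}
Assume $\PP(\rho,s)$. Let $G$ be a binary tree of AND and OR gates whose $N$ leaves are formulas of the class, called blocks. Suppose that each block has size between $1$ and $b$, and that their total size is $W$. Then $G$ can be settled on every nonempty $V$ at cost
\[
\rho W/2+sN+\sqrt{bW}.
\]
\end{lemma}
\begin{proof}
Label the edge from a gate $g$ of the tree to its input $g'$ by $|g'|/|g|$. For a block $B$, let $\alpha(B)$ be the product of the labels on the edges leaving AND gates on the path from the root to $B$. Let $\beta(B)$ be the corresponding product for OR gates. With $\tau=\sqrt{b/W}$ we have
\[
\alpha(B)\beta(B)=|B|/W\le\tau^2,
\]
so every block has $\alpha(B)\le\tau$ or $\beta(B)\le\tau$. One of these two kinds has total size at least $W/2$. We assume it is the first, and call those blocks \emph{thin}. The other case is symmetric, exchanging AND with OR and $0$ with $1$.

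Settle the blocks that are not thin, one after another. This costs at most $\rho W/2+sN$ and leaves a refinement $V'$. If $G$ is identically $1$ on $V'$ we are done. Otherwise choose $x\in V'$ with $G(x)=0$. Descend from the root, following both inputs of each OR gate and one input with value $0$ at $x$ of each AND gate. We reach a set $\mathcal Q$ of blocks that are all $0$ at $x$, and $G$ is $0$ wherever they are all $0$. The two labels below a gate sum to $1$, so $\sum_{B\in\mathcal Q}\beta(B)=1$.

Fix the variables of the thin blocks in $\mathcal Q$ to their values at $x$. The resulting set contains $x$, so it is a refinement of $V'$, and its cost is at most
\[
\sum_{B\in\mathcal Q\text{ thin}}W\alpha(B)\beta(B)\le\tau W=\sqrt{bW}.
\]
The thin blocks of $\mathcal Q$ are $0$ on this refinement. The other blocks of $\mathcal Q$ are constant on $V'$ and are $0$ at $x$, so they are $0$ on it too. Thus so is $G$.
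\end{proof}

To control the term $sN$ we must exclude formulas with many tiny blocks. Call $F$ \emph{$\rho'$-reducible on $V$} if, for some $r\ge1$, there is a refinement of $V$ of cost $\rho'r$ on which $F$ agrees with a formula of the class of size at most $|F|-r$. Otherwise call it $\rho'$-irreducible. If a subformula of $F$ is reducible then so is $F$.

\begin{lemma}\label{lem:greedy}
Let $S\ge1$. If every formula $F$ with $S<|F|\le dS$ is $\rho'$-reducible on every nonempty $V$, then $\PP(\rho',S)$ holds.
\end{lemma}
\begin{proof}
In a formula of size greater than $S$, a minimal subformula of size greater than $S$ has size at most $dS$. We can therefore keep reducing the formula, paying at most $\rho'$ per leaf removed, until its size is at most $S$. We then fix its remaining variables to their values at a point of the current set.
\end{proof}

Suppose $F$ is $\rho'$-irreducible on $V$, and $\rho'\ge1/K$. We will use two facts.
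\begin{enumerate}
\item[(I)] No subformula $g$ can be settled on $V$ at cost $\rho'|g|$. In particular none is constant on $V$.
\item[(II)] If $g'$ is an input of an AND or OR gate $g$, then $|g'|>|g|/K$.
\end{enumerate}
Fact (I) is the definition with $r=|g|$. For (II), since $g'$ is not constant, at some $x\in V$ it takes the value that determines $g$. Fixing the variables of $g'$ as in $x$ settles $g$ at cost $|g'|$, and (I) applies.

\paragraph{De Morgan formulas.}
Assume $\PP(\rho,s)$ and put $K=2/\rho$. We claim that
\begin{equation}\label{eqn:step-a}
\PP\bigl(3\rho/4,\ 64K^4s\bigr)
\end{equation}
holds. Let $b=4K^2s$ and $S=16K^2b=64K^4s$. By Lemma~\ref{lem:greedy} it suffices to rule out a formula $F$ of size $W>S$ that is $(3\rho/4)$-irreducible on some $V$. Note that $3\rho/4\ge1/K$. Take as blocks the maximal subformulas of $F$ of size at most $b$. The parent of each has size greater than $b$, so by (II) each has size greater than $b/K$, and there are at most $KW/b$ of them. Lemma~\ref{lem:andor} settles $F$ at cost at most
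\[
W\left(\frac\rho2+\frac{sK}{b}+\sqrt{\frac bW}\right)\le W\left(\frac\rho2+\frac1{4K}+\frac1{4K}\right)=\frac{3\rho}4W,
\]
contradicting (I). This proves \eqref{eqn:step-a}.

Starting from $\PP(1,1)$ and applying \eqref{eqn:step-a} $j$ times gives $\PP((3/4)^j,s_j)$ with $\log s_j=O(j^2)$. For a suitable $j=\Theta(\sqrt{\log L})$ we have $s_j\le\sqrt L$, and then $\cert(f)\le(3/4)^jL+\sqrt L$. This proves Theorem~\ref{thm:structure}(a).

\paragraph{The full binary basis.}
Assume $\PP(\rho,s)$ and again put $K=2/\rho\ge2$. We claim that
\begin{equation}\label{eqn:step-b}
\PP\bigl(7\rho/8,\ K^{C\log K}s\bigr)
\end{equation}
holds. Let $J=\lceil\log K\rceil$, $b_0=24K^2s$, $b_{i+1}=64K^3b_i$ and $S=b_J/2$. By Lemma~\ref{lem:greedy} it suffices to rule out a formula $F$ with $b_J/2<|F|\le b_J$ that is $(7\rho/8)$-irreducible on some $V$.

Define the formal degree $D(g)$ to be $1$ at a leaf, the sum of the formal degrees of the inputs at an AND or OR gate, and their maximum at an XOR gate. Then $g$ is computed by a polynomial $p$ of degree at most $D(g)$, and refining by $p$ or by $1+p$ settles $g$. By (I), every subformula thus has $D(g)>|g|/K$.

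Form a subtree $T$ by descending from the root, keeping both inputs of each AND or OR gate and one input of largest formal degree at each XOR gate. It has exactly $D(F)$ leaves. Moreover,
\begin{equation}\label{eqn:balanced}
|g'|>|g|/K\quad\text{for every edge of $T$ from a gate $g$ to an input $g'$.}
\end{equation}
At AND and OR gates this is (II), and at an XOR gate we have $|g'|\ge D(g')=D(g)>|g|/K$.

For $0\le i\le J$ let $\cB_i$ be the set of topmost nodes of $T$ of size at most $b_i$, and let $m_i$ be their total size. (Sizes are always those of subformulas of $F$.) We have $m_0\ge D(F)>|F|/K$ and $m_J=|F|$. Since $2^J\ge K$, some $i<J$ has $m_i\ge m_{i+1}/2$. Each member of $\cB_i$ lies at or below exactly one member of $\cB_{i+1}$. Hence for some $g\in\cB_{i+1}$, the members of $\cB_i$ within $g$ have total size $W\ge|g|/2$. Call these members blocks, and let $N$ be their number.

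We have $|g|>b_{i+1}/K$: if $g\ne F$ this follows from \eqref{eqn:balanced}, and if $g=F$ from $|F|>b_J/2$. In particular $g$ is not a block. By \eqref{eqn:balanced} again every block has size greater than $b_i/K$, so $N\le K|g|/b_i$.

Consider the part of $T$ between $g$ and the blocks. It has $N-1$ AND and OR gates. Its XOR gates form fewer than $2N$ maximal paths, since each such path ends just above an AND gate, an OR gate or a block. For each path, form the XOR of the subformulas that hang off it outside $T$. These formulas have total size $|g|-W$, and we settle them all at cost $\rho(|g|-W)+2sN$. Each path now either copies or negates the value at its lower end. After moving negations down, $g$ agrees on the current set with a tree of AND and OR gates over the blocks or their negations. We settle this tree by Lemma~\ref{lem:andor}. The total cost is at most
\begin{align*}
\rho\left(|g|-\frac W2\right)+3sN+\sqrt{b_i|g|}
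&\le|g|\left(\frac{3\rho}4+\frac{3sK}{b_i}+\sqrt{\frac{b_iK}{b_{i+1}}}\right)\\
&\le|g|\left(\frac{3\rho}4+\frac1{8K}+\frac1{8K}\right)=\frac{7\rho}8|g|,
\end{align*}
contradicting (I). This proves \eqref{eqn:step-b}.

Applying \eqref{eqn:step-b} $j$ times gives $\PP((7/8)^j,s_j)$ with $\log s_j=O(j^3)$. Choosing $j=\Theta((\log L)^{1/3})$ so that $s_j\le\sqrt L$ proves Theorem~\ref{thm:structure}(b).

\begin{remark}
The bounds also apply to error reduction. Suppose $F$ distinguishes independent bits of mean $\eps$ from independent bits of mean $1-\eps$, with error at most $\delta$ in each case. By the proof of Lemma~\ref{lem:tolerant}, a nonzero multilinear $p$ equals $1$ with probability at least $\eps^{\deg p}$ under both distributions. Hence $\imm(F)\ge\log(1/\delta)/\log(1/\eps)$, and for fixed $\eps$ no finite basis allows size $O(\log(1/\delta))$. For read-once formulas stronger bounds are known \cite{Boppana85,DubinerZ97}.
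\end{remark}

\begin{remark}
The only property of approximate majority that we used is tolerance, and Section~\ref{sec:upper} shows that little more can be obtained from it for De Morgan formulas. Approximate majority has a further property that the construction does not provide: its forcing assignments, all zeros and all ones, do not depend on the set $S$. We do not know whether this is enough to require size $n^{1+\Omega(1)}$.
\end{remark}

\appendix

\section{No finite basis gives linear size}\label{app:basis}

Here we prove Theorem~\ref{thm:structure}(c). The class now consists of formulas with arbitrary gates of fan-in at most $d$, where $d\ge2$, and constants may depend on $d$. The plan is to settle everything except a small set of blocks, chosen so that what remains is a parity or a tree of AND and OR gates.

Assume $\PP(\rho,s)$ and set
\[
K=2/\rho,\qquad u=\lceil(2dK)^2\rceil,\qquad R=2dK^2u^{2d},\qquad b=5d^2KRs .
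\]
We claim that
\begin{equation}\label{eqn:step-c}
\PP\bigl(\rho',\,Rb\bigr)\quad\text{holds for }\rho'=\rho-\frac1{dR}.
\end{equation}
Note that $\rho'\ge1/K$. By Lemma~\ref{lem:greedy} it suffices to rule out a formula $F$ with $Rb<|F|\le dRb$ that is $\rho'$-irreducible on some $V$. In place of (II) we use the following.
\begin{enumerate}
\item[(III)] Let $z$ be an input of a gate $g$ whose other inputs have total size at most $|g|/K$. Then $g=z\oplus g_0$ on $V$, where $g_0$ is $g$ with $z$ replaced by $0$.
\end{enumerate}
Indeed, otherwise there is an $x\in V$ at which the values of the other inputs make the gate independent of $z$. Fixing their variables as in $x$ settles $g$ at cost $|g|/K$, contrary to (I).

\paragraph{There are many blocks.}
Let the blocks be the minimal subformulas of size greater than $b$. They are disjoint and have size at most $db$. We show by induction that a subformula $g$ containing $j\ge1$ blocks agrees on $V$ with a polynomial of degree at most $(2j-1)Kdb$. This is clear if $|g|\le Kdb$. Otherwise $g$ has an input of size greater than $b$. If it has exactly one, then (III) applies, and $g_0$ has degree at most $db$. If it has at least two, then its degree is at most the sum of the degrees of its inputs, which is at most $(2j-2)Kdb+db$. This completes the induction. By (I), the number $j$ of blocks in $F$ therefore satisfies $2jKdb>|F|/K>Rb/K$, that is, $j>u^{2d}$.

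\paragraph{Passing to two-input gates.}
A subformula with $j\ge1$ blocks contains a set of at least $j^{1/d}$ blocks such that no gate has three inputs containing members of the set. To see this, keep at each gate the two inputs with the most blocks, say $j_1\ge j_2$, and use induction together with
\[
\bigl(j_1+(d-1)j_2\bigr)^{1/d}\le j_1^{1/d}+j_2\,j_1^{1/d-1}\le j_1^{1/d}+j_2^{1/d}.
\]
Fix such a set $U$ in $F$ with exactly $u^2$ blocks.

Consider the gates lying above a block of $U$. Call an input of such a gate a \emph{side input} if it contains no block of $U$. The side inputs and the blocks of $U$ partition the leaves of $F$. Call the gate \emph{linear} if all its inputs but one are side inputs and these have total size at most $b/K$, and \emph{special} otherwise. Fact (III) applies to linear gates, since they have size greater than $b$. There are at most $u^2+K|F|/b\le2dKR$ special gates. A maximal path of linear gates ends just above a special gate or a block of $U$, so there are at most $3dKR$ such paths.

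Settle each side input of each special gate. For each maximal path of linear gates $g$, settle the XOR of the formulas $g_0$ along it. Every special gate is now a function of at most two inputs, and every path copies or negates the value at its lower end. So on the current set $F$ agrees with a constant, or with a tree of AND, OR and XOR gates whose leaves are distinct blocks of $U$ or their negations.

\paragraph{Passing to one kind of gate.}
In such a tree, let $a_1$ be the largest size of a set of leaves in which any two have an XOR gate as lowest common ancestor. Define $a_2$ in the same way for AND and OR gates. At every gate one of the two quantities is the sum of its values at the inputs and the other is the maximum. By induction, $a_1a_2$ is thus at least the number of leaves.

If at least $u$ blocks of $U$ do not occur in the tree, let $U'$ consist of $u$ of them. Otherwise the tree has more than $(u-1)^2$ leaves, so $\max\{a_1,a_2\}\ge u$, and we let $U'$ be a set of $u$ blocks witnessing this. Settle each block of $U\setminus U'$. Now $F$ agrees with a constant, a parity, or a tree of AND and OR gates, over some of the blocks of $U'$ or their negations.

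Let $W\in[ub,dub]$ be the total size of $U'$. A parity of blocks has degree at most $db$, and Lemma~\ref{lem:andor} applies to a tree of AND and OR gates. In all cases we can thus settle $F$ at a further cost of $\rho W/2+su+db\sqrt u$. The total cost is at most
\[
\rho|F|-\frac{\rho W}2+db\sqrt u+s\bigl(2d^2KR+3dKR+u^2\bigr).
\]
The last term is at most $5d^2KRs=b$. Also $\rho W/2\ge ub/K$, while $db\sqrt u\le ub/(2K)$ and $ub/(2K)\ge2b$ by the choice of $u$. The cost is therefore at most $\rho|F|-b\le\rho'|F|$, contradicting (I). This proves \eqref{eqn:step-c}.

\paragraph{Iterating.}
Let $K_0\ge2$. As long as $\rho>2/K_0$, one application of \eqref{eqn:step-c} decreases $\rho$ by at least $K_0^{-C}$ and multiplies $s$ by at most $K_0^C$. Starting from $\PP(1,1)$, we thus reach $\PP(2/K_0,s)$ with $\log s\le K_0^{C'}$, for a constant $C'$ depending only on $d$. For large $L$, taking $K_0=(\frac12\log L)^{1/C'}$ gives $\imm(f)\le2L/K_0+\sqrt L$, which is Theorem~\ref{thm:structure}(c) with $c_d=1/C'$.

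\end{document}
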